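\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{flushleft}
{\large \bf On the mean-field and inviscid limits for vortices of both signs}\\[2em]
{\bf Abstract:}
We prove the mean-field limit of the planar point vortex system with circulations of both signs, globally in time and for deterministic initial positions. The limiting vorticity may be any compactly supported H\"older function. Besides the convergence of the initial measures and of their Hamiltonians, we only ask that vortices of opposite sign are not paired on small scales, in a scale-invariant sense. The proof rests on an estimate that keeps the two signs apart and involves no $L^p$ norm of the data. The estimate tolerates viscosity. It therefore also shows that, for short times, vanishing viscosity limits solve the Euler equations when the initial datum is a vortex sheet whose strength changes sign to an order greater than one.
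\end{flushleft}

\vspace{2em}

\section{Introduction}

Wakes, jets and the flow behind a wing contain vorticity of both signs, and the sign matters for the way in which nearby vortices interact. Two vortices of equal sign circle around each other, so that their fast motion stays local. Two vortices of opposite sign can form a dipole, which travels at a speed inversely proportional to its size. Moreover, a tight pair of equal sign raises the Hamiltonian, while a tight dipole lowers it. For these reasons, much of the theory of singular planar flows is restricted to vorticity of one sign.

A basic example is the derivation of the Euler equations from the Helmholtz--Kirchhoff system when the number of point vortices tends to infinity. For positive circulations, Schochet \cite{Schochet96} and Liu and Xin \cite{LiuXin01} proved convergence to weak solutions. The modulated energy method of Duerinckx \cite{Duerinckx16} and Serfaty \cite{Serfaty20}, extended to bounded vorticities by Rosenzweig \cite{Rosenzweig22}, gives convergence to the unique solution for all deterministic data whose Hamiltonians converge. With both signs, the modulated energy of the point vortices is no longer coercive, and the available results are of three kinds. Goodman, Hou and Lowengrub \cite{GHL90} place the vortices on a regular grid and need a smooth vorticity. Hauray \cite{Hauray09} treats more general positions, but for kernels less singular than the Biot--Savart kernel. Finally, one may choose the data at random, as in \cite{Schochet96} or in the relative entropy method of Jabin and Wang \cite{JabinWang18}. To our knowledge, a deterministic mean-field theorem for the true kernel, with both signs and without a grid structure, has remained open.

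In the viscous setting, the same obstacle appears in the vortex sheet problem of DiPerna and Majda \cite{DiPernaMajda87}. Vanishing viscosity limits are known to solve the Euler equations if the singular part of the vorticity has one sign \cite{Delort91,Majda93,Schochet95}, or if it has one sign on each side of an axis of odd symmetry \cite{LNX01}. Without a sign condition, weak solutions were built by convex integration in \cite{MengualSzekelyhidi23}, and existence for general vortex sheet data is the subject of the recent preprints \cite{Li26,Sheets26}. As far as we know, these works do not identify the limit of the Navier--Stokes solutions.

Our starting point is the paper of Ceci and Seis \cite{CeciSeis24} on finitely many concentrated vortices in a viscous fluid, which builds on the method of Marchioro and Pulvirenti \cite{MarchioroPulvirenti93}. They split the vorticity into components of one sign, and they cut the velocity into a Lipschitz part and a singular remainder. The oddness of the kernel tames the self-interaction. An iteration then shows that the mass which strays from a component is small enough to outweigh the large $L^p$ norms allowed by parabolic smoothing.

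We keep this scheme and change it in two places. \emph{First}, the radius of the cut-off depends on the position. It is comparable to the distance to the other sign, and it is transported by the Lipschitz part of the velocity. This allows the two signs to touch in the limit. \emph{Second}, we replace the iteration by a quadratic differential inequality for exponential moments. This requires neither concentration nor integrability of the data, and so it applies to Dirac masses. Moments of high order are a familiar tool in the confinement of nonnegative vorticity, see \cite{ISG99} and the recent work \cite{CaoFanWang26}, and the majorant with which we close the inequality is a classical device from the Cauchy--Kovalevskaya theory.

As a result, we obtain the deterministic mean-field limit with both signs, for all times and all compactly supported H\"older vorticities. We also obtain a partial answer to the viscous problem, which covers a class of sign-changing sheets without any symmetry, for short times.

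\medskip

\emph{Organization of the paper.} Section \ref{Sec2} contains the hypotheses and the main results. All proofs are given in Section \ref{Sec3}, except for an elementary inequality that is verified in the appendix.

\section{Mathematical setting}\label{Sec2}

We consider the vorticity equation
\begin{equation}\label{NS}
\partial_t\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad u=K*\omega,\qquad K(z)=\frac1{2\pi}\frac{z^\perp}{|z|^2},
\end{equation}
in $\R^2$, with viscosity $\nu\ge0$. Its discrete counterpart is the point vortex system
\begin{equation}\label{PV}
\frac{d}{dt}x_i=\sum_{j\ne i}a_jK(x_i-x_j),\qquad i=1,\dots,N,
\end{equation}
with circulations $a_i\in\R\setminus\{0\}$. We identify a configuration of distinct points with the measure $\sum_ia_i\delta_{x_i}$, and we put $K(0)=0$. The Hamiltonian
\[
H(\omega)=\iint_{x\ne y}g(x-y)\,d\omega(x)\,d\omega(y),\qquad g(z)=-\frac1{2\pi}\log|z|,
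\]
is conserved by \eqref{PV} and by classical solutions of \eqref{NS} with $\nu=0$.

We next quantify how well the two signs of a finite measure $\omega$ are separated. Let $S_+$ and $S_-$ be the supports of its positive and negative parts, and set
\[
D_\omega(x)=\dist(x,S_+)+\dist(x,S_-).
\]
This function is $2$-Lipschitz, and on the support of $\omega$ it is the distance to the other sign. We define
\begin{equation}\label{defA}
A_r(\omega)=\sup_{z\in\R^2}\int_{\{D_\omega\le r\}}\frac{d|\omega|(y)}{|y-z|^2+D_\omega(y)^2},\qquad A(\omega)=A_\infty(\omega).
\end{equation}
If one of the signs is absent, then $D_\omega=\infty$ and $A(\omega)=0$. The quantity $A$ is an inverse time. It bounds the strain that the vorticity would produce if each of its elements were smeared out over a disc of radius $D_\omega$. It stays finite when vortices of equal sign come arbitrarily close to each other.

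Let $\omega_0\in C^\alpha_c(\R^2)$, with $\alpha\in(0,1)$, be of arbitrary sign. The Euler equations then have a unique global solution $\omega$. On bounded time intervals, it is bounded in $C^\alpha$ with bounded support, and its velocity is Lipschitz in space, see \cite[Chapter 4]{MajdaBertozzi02}. We approximate $\omega_0$ by configurations $\omega_0^n=\sum_{i=1}^{N}a_i\delta_{x_i}$, where $N$, $a_i$ and $x_i$ depend on $n$, and we make three hypotheses. The first one concerns the measures,
\begin{equation}\label{H1}
\omega_0^n\rightharpoonup\omega_0\ \text{weakly},\qquad \max_i|a_i|\to0,\qquad \sup_n\sum_i|a_i|(1+|x_i|)<\infty .
\end{equation}
The second one is the usual condition of the modulated energy method,
\begin{equation}\label{H2}
H(\omega_0^n)\to H(\omega_0).
\end{equation}
The third one excludes dipoles on microscopic scales,
\begin{equation}\label{H3}
\lim_{r\to0}\limsup_{n\to\infty}A_r(\omega^n_0)=0 .
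\end{equation}
It is void if all circulations have the same sign.

\begin{theorem}\label{th1}
Assume \eqref{H1}, \eqref{H2} and \eqref{H3}, and let $T>0$ be arbitrary. For all large $n$, the solution $\omega^n(t)$ of \eqref{PV} with datum $\omega_0^n$ has no collision in $[0,T]$, and
\[
\sup_{t\in[0,T]}\left|\int\phi\,d\omega^n(t)-\int\phi\,\omega(t)\,dx\right|\to0
\]
for every bounded continuous function $\phi$. Moreover, the three hypotheses hold again at every time $t\in[0,T]$.
\end{theorem}

Hypothesis \eqref{H3} cannot be relaxed to a bound on $A(\omega_0^n)$. Indeed, three vortices with circulations $2,2,-1$ can collapse in finite time, see \cite[Chapter 4]{MarchioroPulvirenti94}. Multiply their circulations by $1/n$ and their positions by $1/\sqrt n$. Then \eqref{H1} and \eqref{H2} hold with $\omega_0=0$, while neither $A$ nor the collapse time depends on $n$.

The hypotheses are met by very irregular discretizations.

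\begin{cor}\label{cor1}
Divide the plane into squares $Q$ of side $h$. Pick an arbitrary point $x_Q$ in each square, and place there a vortex of circulation $a_Q=h^2\omega_0(x_Q)$, unless this number is zero. Suppose that any two vortices are at distance at least $e^{-1/h}$, and that any two of opposite sign are at distance at least $h^\beta$, for a fixed $\beta<2/(2-\alpha)$. Then the conclusion of Theorem \ref{th1} holds as $h\to0$.
\end{cor}

We now turn to viscous flows. A \emph{vortex sheet datum} is a compactly supported finite measure $\omega_0$ with $u_0=K*\omega_0\in L^2_{\rm loc}$. For $\nu>0$, we let $\omega^\nu$ be the solution of \eqref{NS} with this datum, and $u^\nu$ its velocity. A \emph{weak solution} of the Euler equations is a divergence-free field $u\in L^\infty(0,T;L^2_{\rm loc})$ such that
\[
\int_0^T\!\!\int \big(u\cdot\partial_t\Xi+u\otimes u:\nabla\Xi\big)\,dx\,dt+\int u_0\cdot\Xi(0)\,dx=0
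\]
for all divergence-free $\Xi\in C_c^\infty([0,T)\times\R^2)$. We assume that
\begin{equation}\label{H4}
\int\frac{\log(2+1/D_{\omega_0})}{D_{\omega_0}^2}\,d|\omega_0|<\infty,
\end{equation}
which implies $A(\omega_0)<\infty$.

\begin{theorem}\label{th2}
There is a universal constant $c>0$ with the following property. Let $\omega_0$ be a vortex sheet datum that takes both signs and satisfies \eqref{H4}, and let $T=c/A(\omega_0)$. Then every sequence $\nu\to0$ has a subsequence along which $u^\nu$ converges weakly-$*$ in $L^\infty(0,T;L^2_{\rm loc})$ to a weak solution of the Euler equations with datum $u_0$. The vorticity of the limit is at all times a measure of total variation at most $|\omega_0|(\R^2)$.
\end{theorem}

The two signs are allowed to meet on one connected sheet.

\begin{cor}\label{cor2}
Let $\omega_0$ have density $\gamma$ with respect to arc length on a compact simple regular $C^1$ curve. Suppose that finitely many points $y_1,\dots,y_m$ cut the curve into arcs on each of which $\gamma$ has one sign, and that $|\gamma(y)|\le C\min_k|y-y_k|^{1+\kappa}$ for some $\kappa>0$. Then the conclusion of Theorem \ref{th2} holds for some $T>0$.
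\end{cor}

We close with the limitations of these results. Theorem \ref{th1} gives no rate of convergence. Theorem \ref{th2} is local in time, and it does not cover a sheet whose strength has a simple zero, for which the integral in \eqref{defA} diverges logarithmically. We do not settle the inviscid limit in that case.

\section{Proofs}\label{Sec3}

We write $a\lesssim b$ if $a\le Cb$, and $a\sim b$ if also $b\lesssim a$. In Subsection \ref{sub1} the constants $C$ are universal. Afterwards they may depend on the data and on $T$, but not on $n$, $h$ or $\nu$.

We use two standard bounds. The first one is $\||K|*f\|_{L^\infty}\lesssim\|f\|_{L^1}^{1/2}\|f\|_{L^\infty}^{1/2}$. The second one says that a solution of $\partial_tf+u\cdot\nabla f=\nu\Delta f$, with $u$ smooth, bounded and divergence-free, satisfies
\begin{equation}\label{Nash}
\|f(t)\|_{L^\infty}\lesssim\frac{\|f(0)\|_{L^1}}{\nu t}
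\end{equation}
with a constant independent of $u$, see \cite{CarlenLoss95} or \cite{CeciSeis24}.

\subsection{Proof of the separation estimate}\label{sub1}

We treat two situations at once. In both of them, $\omega_+(t)$ and $\omega_-(t)$ are nonnegative measures for $t\in[0,T]$. We write $\omega=\omega_+-\omega_-$ and $u=K*\omega+F$.
\begin{itemize}
\item[(P)] Here $\nu=0$ and $F=0$. The measure $\omega$ solves \eqref{PV} on $[0,T]$, and $\omega_\pm$ are its positive and negative parts.
\item[(V)] Here $\nu>0$. The field $u$ is smooth and divergence-free, and it is bounded together with its derivatives. The components solve $\partial_t\omega_\pm+u\cdot\nabla\omega_\pm=\nu\Delta\omega_\pm$ with data in $C_c^\infty$.
\end{itemize}
The initial values $\bar\omega_\pm$ are assumed to have masses $M_\pm>0$ and supports $S_\pm$ at distance $d>0$. We set $M=M_++M_-$ and $\bar\omega=\bar\omega_+-\bar\omega_-$.

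\begin{prop}\label{prop1}
There are universal constants $\eta,c_1>0$ such that the following holds. Suppose that $TA(\bar\omega)\le\eta$ and, in case (V), that
\begin{equation}\label{small}
\int_0^T\|F\|_{L^\infty}\,dt\le\eta d,\qquad \nu T\log\Big(2+\frac M\nu\Big)\le\eta d^2 .
\end{equation}
Then for every $t\in[0,T]$ there are decompositions $\omega_\pm=\tilde\omega_\pm+\hat\omega_\pm$ into nonnegative measures, such that $\tilde\omega_+$ and $\tilde\omega_-$ have disjoint supports and $\tilde\omega=\tilde\omega_+-\tilde\omega_-$ satisfies
\begin{equation}\label{sep}
A(\tilde\omega(t))\lesssim A(\bar\omega),\qquad A_r(\tilde\omega(t))\lesssim A_s(\bar\omega)+\frac rsA(\bar\omega)\quad\text{for all }r,s>0 .
\end{equation}
In case (P), we have $\hat\omega_\pm=0$. In case (V), we have $\|\hat\omega_\pm\|_{L^1}\lesssim Me^{-c_1d^2/(\nu T)}$.
\end{prop}

The statement is invariant under rescaling of space and time, so we assume that $T=d=1$. The constant $\eta$ is chosen at the end, and no implicit constant depends on it.

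We begin with a length scale $\bar\ell$ and a function $\bar\rho$ that distinguishes the two signs. For a positive function $\ell$, we write
\[
[f]_\ell=\sup_{\R^2}\big(\ell|\nabla f|+\ell^2|\nabla^2f|\big).
\]

\begin{lemma}\label{lem1}
There are $C^2$ functions $\bar\ell\sim D_{\bar\omega}$ and $\bar\rho:\R^2\to[0,1]$ with
\[
\bar\rho=0\text{ on }S_+,\qquad\bar\rho=1\text{ on }S_-,\qquad[\log\bar\ell]_{\bar\ell}\le1,\qquad[\bar\rho]_{\bar\ell}\le1 .
\]
Let $\cW$ be the family that consists of the constant $1$ and the weights
\[
\bar W_{z,r}(x)=\frac1{(|x-z|^2+\bar\ell(x)^2)(1+\bar\ell(x)/r)},\qquad z\in\R^2,\ r\in(0,\infty].
\]
Then $[\log\bar W]_{\bar\ell}\lesssim1$ for all $\bar W\in\cW$.
\end{lemma}

\begin{proof}
By \cite[Chapter VI, Theorem 2]{Stein70}, there are functions $\Delta_\pm\sim\dist(\cdot,S_\pm)$ that are smooth outside $S_\pm$ and satisfy $|\nabla^k\Delta_\pm|\lesssim\Delta_\pm^{1-k}$ for $k\le2$, with universal constants. Hence $\Delta_\pm^4\in C^2(\R^2)$ and $|\nabla^k\Delta_\pm^4|\lesssim D_{\bar\omega}^{4-k}$. We set
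\[
\bar\ell=c_0(\Delta_+^4+\Delta_-^4)^{1/4},\qquad\bar\rho=\frac{\Delta_+^4}{\Delta_+^4+\Delta_-^4}.
\]
For $k=1,2$, the derivatives of order $k$ of $\log\bar\ell$ and $\bar\rho$ are $O(D_{\bar\omega}^{-k})$, uniformly in $c_0$. So both seminorms are at most $1$ if $c_0$ is a small universal constant. In particular, $|\nabla\bar\ell|\le1$ and $\bar\ell|\nabla^2\bar\ell|\le2$. The bound on $\log\bar W$ follows by differentiating the logarithm of each factor.
\end{proof}

Notice that $\bar\ell\gtrsim1$, because $D_{\bar\omega}\ge d=1$. We fix a smooth radial cut-off $\chi$ with values in $[0,1]$, equal to $1$ on $B_{1/20}(0)$ and supported in $B_{1/10}(0)$. The regularized kernel $K_l(z)=(1-\chi(z/l))K(z)$ satisfies
\begin{equation}\label{Kl}
|\nabla^kK_l(z)|\lesssim_k(|z|+l)^{-1-k},\qquad|\partial_lK_l(z)|\lesssim l^{-2}.
\end{equation}
In the next lemma, we construct the Lipschitz part of the velocity together with the scale that it transports.

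\begin{lemma}\label{lem2}
There is a continuous vector field $u^L$, bounded together with its spatial derivatives, whose flow $Z_t$ satisfies
\begin{equation}\label{uL}
u^L(t,x)=\int K_{\ell(t,y)}(x-y)\,\omega(t,dy),\qquad\ell(t,\cdot)=\bar\ell\circ Z_t^{-1}.
\end{equation}
Suppose that $\eta$ is small and that
\[
\cA(s):=\sup_z\int\frac{(\omega_++\omega_-)(s,dy)}{|y-z|^2+\ell(s,y)^2}\le\sqrt\eta\qquad\text{for all }s<t .
\]
Then $Z_t$, $Z_t^{-1}$ and $\ell(t,\cdot)$ are $2$-Lipschitz, and $[\bar f\circ Z_t^{-1}]_{\ell(t)}\le2[\bar f]_{\bar\ell}$ for every $\bar f\in C^2$.
\end{lemma}

\begin{proof}
Let $v$ be a bounded continuous field that is Lipschitz in space. Transport $\bar\ell$ by its flow, call the result $\ell^v$, and let $V[v]$ be the integral in \eqref{uL} formed with $\ell^v$. Since $\ell^v\gtrsim1$, the bounds \eqref{Kl} control $V[v]$ and its spatial derivatives by multiples of $M$, independently of $v$. For two fields whose Lipschitz constants obey this bound, \eqref{Kl} and Gronwall's lemma give
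\[
\|V[v](t)-V[v'](t)\|_{L^\infty}\lesssim M\|\ell^v(t)-\ell^{v'}(t)\|_{L^\infty}\le C(M)\int_0^t\|v-v'\|_{L^\infty}\,ds .
\]
Thus the Picard iterates converge to a fixed point $u^L$.

By \eqref{Kl}, we have $|\nabla u^L|\lesssim\cA\le\sqrt\eta$, which gives the Lipschitz bounds. These imply $\ell(x)\le\ell(y)+2|x-y|$, so that \eqref{Kl} also yields $\ell|\nabla^2u^L|\lesssim\cA$. Let $f=\bar f\circ Z_t^{-1}$. We differentiate the transport equation for $f$ twice and use that $\ell$ is constant along the flow. We find that $\ell|\nabla f|+\ell^2|\nabla^2f|$ grows along the flow at a relative rate $\lesssim|\nabla u^L|+\ell|\nabla^2u^L|\lesssim\sqrt\eta$.
\end{proof}

From now on, $\rho$ and $W$ denote $\bar\rho\circ Z_t^{-1}$ and $\bar W\circ Z_t^{-1}$. We call $x$ and $y$ \emph{neighbors} if $|x-y|\le\frac1{10}\max\{\ell(x),\ell(y)\}$. Suppose that the conclusion of Lemma \ref{lem2} holds. On the segment between two neighbors, $\ell$ is then at least $\frac45\max\{\ell(x),\ell(y)\}$, the functions $\ell$ and $W$ vary by bounded factors, and
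\begin{equation}\label{neigh}
|\rho(x)-\rho(y)|\le\frac{5|x-y|}{2\max\{\ell(x),\ell(y)\}}\le\frac14 .
\end{equation}
We also have
\begin{equation}\label{Wcomp}
W_{z,r}(t,y)\sim\frac1{(|y-Z_t(z)|^2+\ell(t,y)^2)(1+\ell(t,y)/r)} .
\end{equation}

To define the decomposition, let $X^\pm_t$ solve $dX=u(t,X)\,dt+\sqrt{2\nu}\,dB_t$, where $B$ is a Brownian motion and $X_0^\pm$ has law $\bar\omega_\pm/M_\pm$. In case (P), this just means that we follow a randomly chosen vortex. In both cases, $\omega_\pm(t)$ is $M_\pm$ times the law of $X^\pm_t$. Let $\tau_+$ be the first time at which $\rho(t,X_t^+)=1/3$, and $\tau_-$ the first time at which $\rho(t,X_t^-)=2/3$. We set
\[
\tilde\omega_\pm(t,E)=M_\pm\,\mathbb P(X_t^\pm\in E,\ \tau_\pm>t),\qquad\hat\omega_\pm=\omega_\pm-\tilde\omega_\pm .
\]
Thus $\tilde\omega_+$ is supported in $\{\rho\le1/3\}$ and $\tilde\omega_-$ in $\{\rho\ge2/3\}$. The total mass $m(t)$ of $\hat\omega_++\hat\omega_-$ is nondecreasing and right-continuous, and $m(0)=0$.

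We put $\mu=0$ in case (P), and $\mu=\eta/(2+M/\nu)$ in case (V). Let $T'\le1$ be the largest time such that
\begin{equation}\label{boot}
\cA(t)\le\sqrt\eta\quad\text{and}\quad m(t)\le\mu\qquad\text{for all }t<T' .
\end{equation}
The function $\cA$ is continuous with $\cA(0)\lesssim\eta$, and in case (P) the function $m$ takes finitely many values. Hence $T'>0$.

For $\bar W\in\cW$ and $\lambda\ge0$, we introduce the exponential moments
\[
\Phi_W(t,\lambda)=M_+\,\mathbb E\big[(We^{\lambda\rho})(t\wedge\tau_+,X^+_{t\wedge\tau_+})\big],\qquad\Psi(t,\lambda)=\sup_z\Phi_{W_{z,\infty}}(t,\lambda).
\]
They are nondecreasing in $\lambda$, and $\Phi_W\ge\int We^{\lambda\rho}\,d\tilde\omega_+$. Since $\bar\rho$ vanishes on $S_+$, we have $\Phi_W(0,\lambda)=\Phi_W(0,0)$ and $\Psi(0,0)\lesssim\eta$.

\begin{lemma}\label{lem3}
For almost every $t<T'$, it holds that
\begin{align*}
|\partial_t\Phi_W(t,\lambda)|&\lesssim(1+\lambda)\int_0^\lambda\Phi_W(t,s)\,\Psi(t,\lambda-s)\,ds\\
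&\quad+(1+\lambda)\Big(\Psi(t,0)+\|F\|_{L^\infty}+\sqrt{\eta/t}+\nu(1+\lambda)\Big)\Phi_W(t,\lambda).
\end{align*}
\end{lemma}

\begin{proof}
The function $\varphi=We^{\lambda\rho}$ is transported by $u^L$ and has bounded derivatives. By It\^o's formula, or by the chain rule in case (P), $\Phi_W$ is absolutely continuous in time and
\begin{equation}\label{Ito}
\partial_t\Phi_W=\int\big((u-u^L)\cdot\nabla\varphi+\nu\Delta\varphi\big)\,d\tilde\omega_+ .
\end{equation}
Lemmas \ref{lem1} and \ref{lem2} and the bound $\ell\gtrsim1$ give $|\nabla^k\varphi|\lesssim(1+\lambda)^k\varphi$ for $k=1,2$. This takes care of the viscous term. Next, we write
\[
u-u^L=u^B[\tilde\omega_+]-u^B[\tilde\omega_-]+u^B[\hat\omega_+-\hat\omega_-]+F,
\]
where
\[
u^B[\sigma](x)=\int\chi\Big(\frac{x-y}{\ell(y)}\Big)K(x-y)\,d\sigma(y).
\]
Only neighbors of $x$ contribute to this integral. By \eqref{neigh}, the field $u^B[\tilde\omega_-]$ therefore vanishes on the support of $\tilde\omega_+$. The third field vanishes in case (P). In case (V), we use $0\le\hat\omega_\pm\le\omega_\pm$ together with \eqref{Nash} and \eqref{boot} to get
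\[
\|u^B[\hat\omega_+-\hat\omega_-]\|_{L^\infty}\lesssim\Big(\mu\,\frac M{\nu t}\Big)^{1/2}\le\sqrt{\eta/t}.
\]

It remains to estimate the self-interaction. We abbreviate $\chi_x=\chi((x-y)/\ell(x))$ and $\chi_y=\chi((x-y)/\ell(y))$. Because $K$ is odd, the contribution of $u^B[\tilde\omega_+]$ to \eqref{Ito} is
\begin{equation}\label{self}
\frac12\iint K(x-y)\cdot\big(\chi_y\nabla\varphi(x)-\chi_x\nabla\varphi(y)\big)\,d\tilde\omega_+(x)\,d\tilde\omega_+(y),
\end{equation}
and the integrand vanishes unless $x$ and $y$ are neighbors. We have $\nabla\varphi=e^{\lambda\rho}b$ with $b=\nabla W+\lambda W\nabla\rho$, and
\[
\ell|b|+\ell^2|\nabla b|\lesssim(1+\lambda)W .
\]
The difference in \eqref{self} equals
\[
(\chi_y-\chi_x)\,b(x)e^{\lambda\rho(x)}+\chi_x\,(b(x)-b(y))\,e^{\lambda\rho(x)}+\chi_x\,b(y)\big(e^{\lambda\rho(x)}-e^{\lambda\rho(y)}\big).
\]
For neighbors, $|\chi_x-1|+|\chi_y-1|\lesssim|x-y|/\ell(y)$. In the last term, we use \eqref{neigh} and the identity
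\[
e^{\lambda\rho(x)}-e^{\lambda\rho(y)}=(\rho(x)-\rho(y))\int_0^\lambda e^{s\rho(x)}e^{(\lambda-s)\rho(y)}\,ds .
\]
Each of the three terms thus contains a factor $|x-y|$, which cancels the singularity of $K$. The integrand in \eqref{self} is bounded by a multiple of
\[
(1+\lambda)\,\frac{W(x)}{\ell(y)^2}\Big(e^{\lambda\rho(x)}+\int_0^\lambda e^{s\rho(x)}e^{(\lambda-s)\rho(y)}\,ds\Big).
\]
Now fix $x$ and let $z=Z_t^{-1}(x)$. By \eqref{Wcomp}, every neighbor $y$ of $x$ satisfies $\ell(y)^{-2}\lesssim W_{z,\infty}(y)$. Integration in $y$ thus produces the factors $\Psi(t,0)$ and $\Psi(t,\lambda-s)$, and integration in $x$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop1}]
In case (V), we define $\lambda_*$ by $1+\lambda_*=\sqrt\eta/\nu$. It is positive for small $\eta$, because $\nu\log2\le\eta$ by \eqref{small}. In case (P), we let $\lambda_*>0$ be arbitrary. We compare the moments with
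\[
G(t,\lambda)=\frac{288\,e^{q(t)(1+\lambda)}}{(1+\lambda)^2},\qquad q(t)=\frac1{12}+C_1\int_0^t\Big(\|F\|_{L^\infty}+\sqrt{\eta/s}\Big)ds,
\]
where $C_1$ is a universal constant. Once $C_1$ is fixed, we take $\eta$ so small that $q\le1/6$ on $[0,1]$. By the appendix,
\begin{equation}\label{major}
G(0,\lambda)\ge1,\qquad\int_0^\lambda G(t,s)G(t,\lambda-s)\,ds\lesssim G(t,\lambda).
\end{equation}
Consider
\[
\Theta(t)=\sup\Big\{\frac{\Phi_W(t,\lambda)}{\Phi_W(0,0)\,G(t,\lambda)}:\ \bar W\in\cW,\ 0\le\lambda\le\lambda_*\Big\}.
\]
Since $\Psi\lesssim Me^{\lambda_*}$, Lemma \ref{lem3} bounds $|\partial_t\log\Phi_W|$ by an integrable function that depends neither on $W$ nor on $\lambda\le\lambda_*$. Hence $\Theta$ is continuous on $[0,T']$, and $\Theta(0)\le1$.

As long as $\Theta\le2$, we have $\Psi\lesssim\eta G$. Lemma \ref{lem3}, \eqref{major} and $\nu(1+\lambda)\le\sqrt\eta$ then yield
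\[
\partial_t\Phi_W\le C_2(1+\lambda)\Big(\|F\|_{L^\infty}+\sqrt{\eta/t}\Big)\Phi_W(0,0)\,G,
\]
with a universal constant $C_2$ that does not depend on $C_1$. We choose $C_1=C_2$. The right-hand side is then $\Phi_W(0,0)\,\partial_tG$, and integration gives $\Theta\le1$. By continuity, $\Theta\le1$ on all of $[0,T']$. In particular,
\begin{equation}\label{moment}
\Phi_W(t,\lambda)\lesssim e^{\lambda/6}\int\bar W\,d\bar\omega_+\qquad\text{for }t\le T',\ \lambda\le\lambda_* .
\end{equation}
The same argument applies to the negative component, with $1-\rho$ in place of $\rho$.

We first use \eqref{moment} with $W=1$. The stopped particles carry the weight $e^{\lambda/3}$, so that
\begin{equation}\label{stray}
m(t)\lesssim Me^{-\lambda_*/6}\qquad\text{for }t\le T'.
\end{equation}
In case (P), we let $\lambda_*\to\infty$ and find $m(T')=0$. In case (V), we set $P=2+M/\nu$. Then $M\le P$, and \eqref{small} gives $1+\lambda_*\ge(\log P)/\sqrt\eta$. Therefore
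\[
m(T')\lesssim P^{1-1/(6\sqrt\eta)}\le 2^{2-1/(6\sqrt\eta)}P^{-1},
\]
and so $m(T')\le\mu/2$ if $\eta$ is small.

We next use \eqref{moment} with $\lambda=0$, which gives
\begin{equation}\label{weights}
\int W_{z,r}\,d(\tilde\omega_++\tilde\omega_-)\lesssim\int\bar W_{z,r}\,d|\bar\omega| .
\end{equation}
Taking $r=\infty$ and recalling \eqref{Wcomp}, we obtain $\cA(T')\lesssim\eta+m(T')\lesssim\eta$. For small $\eta$, both conditions in \eqref{boot} would thus persist beyond $T'$ if $T'<1$. Hence $T'=1$, and \eqref{stray} is the claimed bound on $\hat\omega_\pm$.

Finally, by \eqref{neigh}, no point of $\supp\tilde\omega_+$ is a neighbor of a point of $\supp\tilde\omega_-$. So these supports are disjoint, and $D_{\tilde\omega}\ge\ell/10$ on both of them. In view of \eqref{Wcomp}, the supremum over $z$ of the left-hand side of \eqref{weights} controls $A_r(\tilde\omega)$. The right-hand side is bounded by a multiple of $A(\bar\omega)$. Splitting it into the regions $\{D_{\bar\omega}\le s\}$ and $\{D_{\bar\omega}>s\}$, we see that it is also bounded by a multiple of $A_s(\bar\omega)+(r/s)A(\bar\omega)$. This proves \eqref{sep}.
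\end{proof}

\subsection{Derivation of the mean-field limit}

We will pass to the limit in quadratic expressions by an argument due to Delort \cite{Delort91} and Schochet \cite{Schochet95}.

\begin{lemma}\label{lem4}
Let $\sigma_n$ be measures of bounded total variation that converge to $\sigma$ in the sense of distributions, and suppose that
\begin{equation}\label{nonconc}
\lim_{\varrho\to0}\limsup_{n\to\infty}\sup_x|\sigma_n|(B_\varrho(x))=0 .
\end{equation}
Let $k(x,y)$ be bounded, and continuous outside the diagonal. Assume that $k$ vanishes at infinity or that the measures $|\sigma_n|$ are tight. Then $\sigma$ has no atoms, and $\iint k\,d\sigma_nd\sigma_n\to\iint k\,d\sigma\, d\sigma$.
\end{lemma}

\begin{proof}
The measure $\sigma$ inherits the bound \eqref{nonconc}. Multiply $k$ by a continuous cut-off that vanishes for $|x-y|\le\varrho/2$ and equals $1$ for $|x-y|\ge\varrho$. The resulting integrals converge. The error is at most $\|k\|_{L^\infty}|\sigma_n|(\R^2)\sup_x|\sigma_n|(B_\varrho(x))$, and similarly for $\sigma$.
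\end{proof}

Each application of Proposition \ref{prop1} may multiply $A$ by a constant, so a plain iteration would stop in finite time. The next lemma shows that this loss is undone in the limit $n\to\infty$. We write $\|\cdot\|_{C^\alpha}$ for the sum of the supremum norm and the H\"older seminorm.

\begin{lemma}\label{lem5}
If \eqref{H1} and \eqref{H3} hold, then
\[
\limsup_{n\to\infty}A(\omega_0^n)\le\frac{2\pi}\alpha\|\omega_0\|_{C^\alpha}+\|\omega_0\|_{L^1}.
\]
\end{lemma}

\begin{proof}
We pass to a subsequence that realizes the upper limit. Let $d^n_\pm$ be the minimum of $1$ and the distance to the vortices of sign $\pm$. We may assume that $d^n_\pm\to d_\pm$ locally uniformly, and that the tight measures $|\omega_0^n|$ converge weakly. We set $D_*=d_++d_-$.

Near a point where $d_->0$, the measures $\omega_0^n$ are eventually nonnegative, and the analogous statement holds for $d_+$. This has two consequences. The limit of $|\omega_0^n|$ coincides with $|\omega_0|\,dx$ on $\{D_*>0\}$, and $d_\pm=0$ wherever $\pm\omega_0>0$.

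Suppose that $D_*(z)=0$. For $s>0$ and large $n$, we have $D_{\omega_0^n}\le3s$ on $B_s(z)$, and thus $|\omega_0^n|(B_s(z))\le10s^2A_{3s}(\omega_0^n)$. By \eqref{H3}, it follows that $\int_{B_s(z)}|\omega_0|\,dx=o(s^2)$. Hence $\omega_0(z)=0$.

We claim that
\begin{equation}\label{holder}
|\omega_0|\le\|\omega_0\|_{C^\alpha}D_*^\alpha .
\end{equation}
It suffices to consider a point $y$ with $D_*(y)<1$ and, say, $\omega_0(y)>0$. Then $d_+(y)=0$, and there is a point $y'$ with $d_-(y')=0$ and $|y-y'|=D_*(y)$. If $\omega_0(y')$ were positive, we would have $D_*(y')=0$, which contradicts the previous paragraph. So $\omega_0(y')\le0$, and \eqref{holder} follows.

Now fix $r\in(0,1)$ and a Lipschitz function $\theta$ with values in $[0,1]$, equal to $0$ on $[0,r/2]$ and to $1$ on $[r,\infty)$. With $D_n=d^n_++d^n_-\le D_{\omega_0^n}$, we have
\[
A(\omega_0^n)\le A_r(\omega_0^n)+\sup_z\int\frac{\theta(D_n(y))}{|y-z|^2+D_n(y)^2}\,d|\omega_0^n|(y).
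\]
The integrands are bounded and Lipschitz, uniformly in $n$ and $z$. By tightness, the integrals therefore converge uniformly in $z$, and their limits are at most
\[
\int\frac{|\omega_0(y)|\,dy}{|y-z|^2+D_*(y)^2}\le\|\omega_0\|_{C^\alpha}\int_{B_1(z)}|y-z|^{\alpha-2}\,dy+\|\omega_0\|_{L^1},
\]
by \eqref{holder}. We conclude by letting $r\to0$.
\end{proof}

\begin{lemma}\label{lem6}
Assume \eqref{H1}, \eqref{H2} and \eqref{H3}, and let $\Lambda>\limsup_nA(\omega_0^n)$. Then the conclusions of Theorem \ref{th1} hold with $T=\eta/\Lambda$.
\end{lemma}

\begin{proof}
We take $n$ large. Up to time $T$, and as long as the solution exists, Proposition \ref{prop1} gives
\begin{equation}\label{An}
A(\omega^n(t))\lesssim1,\qquad A_r(\omega^n(t))\lesssim A_{\sqrt r}(\omega^n_0)+\sqrt r .
\end{equation}
These bounds are trivial if only one sign is present. The second one propagates \eqref{H3}.

\emph{A priori bounds.} If $a_ia_j<0$, then $D_{\omega^n}(x_j)\le|x_i-x_j|$. Choosing $z=x_i$ in \eqref{defA} and summing over $i$, we infer from \eqref{An} that
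\begin{equation}\label{opp}
\sum_{a_ia_j<0}\frac{|a_ia_j|}{|x_i-x_j|^2}\lesssim1 .
\end{equation}
Let $\phi(x)=(1+|x|^2)^{1/2}$, and consider the time derivative of $\sum_i|a_i|\phi(x_i)$. Pairs of equal sign give a bounded contribution after symmetrization, because $\nabla\phi$ is Lipschitz. Pairs of opposite sign give a bounded contribution by \eqref{opp}. Hence
\begin{equation}\label{first}
\sum_i|a_i|(1+|x_i(t)|)\lesssim1 .
\end{equation}
The negative part of $g(x-y)$ is at most $|x|+|y|$, and its positive part $g_+$ is at most $|x-y|^{-2}$. The conservation of $H$, together with \eqref{opp} and \eqref{first}, thus yields
\begin{equation}\label{logs}
\sum_{i\ne j}|a_ia_j|\,g_+(x_i-x_j)\lesssim1 .
\end{equation}
For fixed $n$, the bounds \eqref{first} and \eqref{logs} rule out escape to infinity and collisions, so the solution exists on $[0,T]$. Since $\sum_ia_i^2\to0$, the bound \eqref{logs} also implies \eqref{nonconc} for $\omega^n(t)$.

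\emph{Compactness.} For $\phi\in C_c^2$, we have
\begin{equation}\label{kphi}
\frac d{dt}\int\phi\,d\omega^n=\iint k_\phi\,d\omega^nd\omega^n,\qquad k_\phi(x,y)=\frac12K(x-y)\cdot(\nabla\phi(x)-\nabla\phi(y)),
\end{equation}
and $k_\phi$ is bounded. Along a subsequence, $\omega^n(t)$ therefore converges weakly to a measure $\omega^*(t)$, uniformly in $t$. By \eqref{first} and \eqref{logs}, the limit has a finite first moment and satisfies $\iint|g(x-y)|\,d|\omega^*|\,d|\omega^*|<\infty$.

We claim that
\begin{equation}\label{lsc}
H(\omega^*(t))\le\lim_{n\to\infty}H(\omega^n(t)).
\end{equation}
Let $g_\varrho(z)=-\frac1{2\pi}\log\max\{|z|,\varrho\}$, so that $0\le g(z)-g_\varrho(z)\le\varrho^2/|z|^2$. In the sum of $a_ia_j(g-g_\varrho)(x_i-x_j)$, we drop the pairs of equal sign and apply \eqref{opp} to the others. This gives
\[
H(\omega^n)\ge\iint g_\varrho(x-y)\,d\omega^nd\omega^n-g_\varrho(0)\sum_ia_i^2-C\varrho^2 .
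\]
We let $n\to\infty$, using \eqref{first}, and then $\varrho\to0$. This proves \eqref{lsc}.

\emph{Identification of the limit.} We use the modulated energy identity of \cite{Duerinckx16,Serfaty20}, whose derivation does not depend on the signs. Let $\psi=g*\omega$, so that $\nabla\psi=u^\perp$, and set
\[
k(x,y)=(u(x)-u(y))\cdot\nabla g(x-y),\qquad k(x,x)=0 .
\]
This kernel is bounded because $u$ is Lipschitz. From $u\cdot\nabla\psi=0$ and the Euler equations, we obtain $\partial_t\psi(x)=\int k(x,y)\,\omega(y)\,dy$ and $\iint k\,\omega\,\omega=0$. Moreover, $k_\psi=-k/2$. In
\[
H(\omega^n-\omega)=H(\omega^n)-2\int\psi\,d\omega^n+H(\omega),
\]
only the middle term depends on time, and so
\[
\frac d{dt}H(\omega^n-\omega)=\iint k\,d(\omega^n-\omega)\,d(\omega^n-\omega).
\]
At $t=0$, the modulated energy tends to zero by \eqref{H1} and \eqref{H2}. For $\sigma=\omega^*-\omega$, we conclude from \eqref{lsc}, Lemma \ref{lem4} and dominated convergence that
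\begin{equation}\label{gronwall}
H(\sigma(t))\le\int_0^t\iint k\,d\sigma\,d\sigma\,ds .
\end{equation}
The measure $\sigma$ has total mass zero and a finite first moment. If it is smooth, then $f=g*\sigma$ satisfies $H(\sigma)=\|\nabla f\|_{L^2}^2$, and an integration by parts gives
\[
\iint k\,d\sigma\,d\sigma=-2\int(u\cdot\nabla f)\,\Delta f\,dx=2\int\nabla u:\nabla f\otimes\nabla f\,dx\le2\|\nabla u\|_{L^\infty}H(\sigma).
\]
These facts extend to our $\sigma$ by mollification and dominated convergence, since $g(x-y)$ is integrable with respect to $|\sigma|\otimes|\sigma|$. Gronwall's lemma in \eqref{gronwall} now shows that $\sigma=0$. The limit is thus unique, and the whole sequence converges. Finally, \eqref{H1} is propagated by \eqref{first}, and \eqref{H2} by the conservation of $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Given $T$, we set
\[
\Lambda=1+\|\omega_0\|_{L^1}+\frac{2\pi}\alpha\sup_{t\le T}\|\omega(t)\|_{C^\alpha}.
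\]
Suppose that the three hypotheses hold at a time $t_0\le T$. Lemma \ref{lem5}, applied at that time, gives $\limsup_nA(\omega^n(t_0))<\Lambda$. By Lemma \ref{lem6}, the conclusions then hold on $[t_0,t_0+\eta/\Lambda]$. Finitely many such steps cover $[0,T]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Condition \eqref{H1} is the convergence of Riemann sums. In the Hamiltonian, there are $O(h^{-2})$ pairs of adjacent squares, and each contributes $O(h^3)$. For all other pairs, $|x_Q-x_{Q'}|\sim|x-y|$ whenever $x\in Q$ and $y\in Q'$. So \eqref{H2} follows by dominated convergence.

Let $D_Q\ge h^\beta$ be the distance from $x_Q$ to the nearest vortex of the other sign. By H\"older continuity, $|a_Q|\lesssim h^2D_Q^\alpha$. Fix $z$. The boundedly many vortices with $|x_Q-z|<2h$ contribute $O(h^{2-\beta(2-\alpha)})=o(1)$ to $A_r$. For the remaining ones with $D_Q\le r$, we have
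\[
\frac{|a_Q|}{|x_Q-z|^2+D_Q^2}\lesssim r^{\alpha/2}h^2|x_Q-z|^{\alpha/2-2}\lesssim r^{\alpha/2}\int_Q|y-z|^{\alpha/2-2}\,dy .
\]
These squares lie in a fixed bounded set, so their sum is $O(r^{\alpha/2})$. This proves \eqref{H3}.
\end{proof}

\subsection{Proof that the viscous vorticity does not concentrate}

We recall some consequences of the energy method, see \cite[Chapters 3 and 11]{MajdaBertozzi02}. A vortex sheet velocity differs from a smooth rotating flow by a field in $L^2(\R^2)$. As a result,
\begin{equation}\label{energy}
\|\omega^\nu(t)\|_{L^1}\le|\omega_0|(\R^2),\qquad\sup_x\|u^\nu(t)\|_{L^2(B_1(x))}\lesssim1
\end{equation}
for $0<t\le T$ and $\nu\le1$. Let $\zeta_\eps$ be a standard mollifier supported in $B_\eps(0)$. The solutions with data $\zeta_\eps*\omega_0$ obey the same bounds. For fixed $\nu$, the difference between their velocities and $u^\nu$ tends to zero in $C([0,T];L^2)$ as $\eps\to0$.

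\begin{proof}[Proof of Theorem \ref{th2}]
We take $c=\eta/4$ and $\nu$ small, and we set $r=\sqrt\nu\log(1/\nu)$. We choose $\eps\in(0,r/4)$ so small that the difference just mentioned is at most $\nu$. It then suffices to consider the solution with datum $\zeta_\eps*\omega_0$, which we again call $\omega^\nu$. We abbreviate $D=D_{\omega_0}$.

\emph{Decomposition.} We write $\omega^\nu=\omega_+-\omega_-+\omega_b$. The three components are advected by $u^\nu$ and diffuse with viscosity $\nu$, and their initial values are
\[
\bar\omega_\pm=\zeta_\eps*\big(\mathbf 1_{\{D>r\}}\,\omega_0^\pm\big),\qquad\bar\omega_b=\zeta_\eps*\big(\mathbf 1_{\{D\le r\}}\,\omega_0\big).
\]
For small $\nu$, both $\bar\omega_\pm$ are nonzero, and we are in case (V) with $F=K*\omega_b$ and $d\ge r/2$. If $y\in\supp\omega_0$ satisfies $D(y)>r$ and $|y'-y|\le\eps$, then $D_{\bar\omega}(y')\ge D(y)-2\eps\ge D(y)/2$. Hence $A(\bar\omega)\le4A(\omega_0)$, so that $TA(\bar\omega)\le\eta$.

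By \eqref{H4}, the mass $M_b=|\omega_0|(\{D\le r\})$ is $o(r^2/\log(1/r))$. From \eqref{Nash}, we get $\|F(t)\|_{L^\infty}\lesssim M_b/\sqrt{\nu t}$, and thus
\[
\frac1d\int_0^T\|F\|_{L^\infty}\,dt\lesssim\frac{M_b}{r\sqrt\nu}=\frac{M_b\log(1/\nu)}{r^2}\to0 .
\]
The second condition in \eqref{small} holds for small $\nu$ as well, because $d^2\ge\frac14\nu\log^2(1/\nu)$. Proposition \ref{prop1} therefore gives
\[
A(\tilde\omega(t))\lesssim1,\qquad\sup_{t\le T}\|\omega^\nu(t)-\tilde\omega(t)\|_{L^1}\to0\quad\text{as }\nu\to0 .
\]

\emph{Absence of concentration.} Fix $t\le T$, $x\in\R^2$ and a small $\varrho$. If $D_{\tilde\omega}(x)\le\sqrt\varrho$, then $|y-x|^2+D_{\tilde\omega}(y)^2\lesssim\varrho$ on $B_\varrho(x)$, and so
\[
|\tilde\omega|(B_\varrho(x))\lesssim\varrho A(\tilde\omega)\lesssim\varrho .
\]
Otherwise, $\tilde\omega$ has one sign on $B_{\sqrt\varrho/2}(x)$, and we can argue as Delort did. Let $\xi$ be a logarithmic cut-off with values in $[0,1]$, equal to $1$ on $B_\varrho(x)$ and to $0$ outside $B_{\sqrt\varrho/2}(x)$, with $\|\nabla\xi\|_{L^2}\lesssim|\log\varrho|^{-1/2}$. By \eqref{energy},
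\[
|\tilde\omega|(B_\varrho(x))\le\Big|\int\xi\,d\tilde\omega\Big|\le\Big|\int\nabla^\perp\xi\cdot u^\nu\,dy\Big|+o(1)\lesssim|\log\varrho|^{-1/2}+o(1),
\]
where $o(1)$ refers to $\nu\to0$. Thus $\omega^\nu(t)$ satisfies \eqref{nonconc}, uniformly in $t\le T$.

\emph{Passage to the limit.} For $\phi\in C_c^\infty$, the identity \eqref{kphi} holds for $\omega^\nu$ with the additional term $\nu\int\Delta\phi\,\omega^\nu dx$. Along a subsequence, $\omega^\nu(t)$ therefore converges in the sense of distributions to a measure $\omega(t)$, for every $t\le T$. By \eqref{energy}, its total variation is at most $|\omega_0|(\R^2)$, and $u^\nu$ converges weakly-$*$ in $L^\infty(0,T;L^2_{\rm loc})$ to $u=K*\omega$. The kernel $k_\phi$ vanishes at infinity, so Lemma \ref{lem4} yields
\[
\int\phi\,d\omega(t)-\int\phi\,d\omega_0=\int_0^t\iint k_\phi\,d\omega\,d\omega\,ds .
\]
For a finite measure whose velocity is in $L^2_{\rm loc}$, the double integral equals $-\int u\otimes u:\nabla\nabla^\perp\phi\,dx$, see \cite{Schochet95}. Every compactly supported divergence-free test field is the rotated gradient of a test function, and so $u$ is a weak solution.
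\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
A bounded density on such a curve has a velocity in $L^2_{\rm loc}$. If $\gamma$ has one sign, the statement is the classical one \cite{Delort91,Majda93}. Otherwise, we use that distances on the curve are comparable to arc length, which gives $D_{\omega_0}(y)\gtrsim s(y):=\min_k|y-y_k|$ on the support. The integral in \eqref{H4} is then bounded by a multiple of the integral of $s^{\kappa-1}\log(2+1/s)$ along the curve, which is finite.
\end{proof}

\section*{Appendix: An elementary estimate}

We verify \eqref{major}. The inequality $e^x\ge x^2/2$, with $x=(1+\lambda)/12$, gives $G(0,\lambda)\ge1$. Next, by symmetry about $s=\lambda/2$,
\[
\int_0^\lambda\frac{ds}{(1+s)^2(1+\lambda-s)^2}\le\frac2{(1+\lambda/2)^2}\int_0^\infty\frac{ds}{(1+s)^2}\le\frac8{(1+\lambda)^2}.
\]
Since $e^{q(1+s)}e^{q(1+\lambda-s)}=e^qe^{q(1+\lambda)}$ and $q\le1/6$, the convolution in \eqref{major} is at most $8\cdot288\,e^{1/6}\,G(t,\lambda)$.

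\end{document}
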